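\documentclass[11pt,a4paper]{article}

\usepackage[left=32mm,right=32mm,top=30mm,bottom=32mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{mathpazo}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\newcommand{\SL}{{\rm SL}}
\newcommand{\N}{{\rm N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\par\nobreak\smallskip}

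\begin{document}

\noindent{\Large\bfseries Systoles of hyperbolic surfaces beyond the Buser--Sarnak constant}

\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We show that the maximal systole of a closed hyperbolic surface of genus $g$ is at least $c\log g$ for an explicit constant $c>\frac43$ and all large $g$. The growth rate of the surfaces of Buser and Sarnak is therefore not optimal. The construction uses arithmetic Fuchsian groups whose traces lie in non-maximal quadratic orders over the fields of a class field tower.

\vspace{1cm}

\section{Introduction}

The systole $\sys(X)$ of a closed orientable hyperbolic surface $X$ is the length of its shortest closed geodesic. It attains a maximum $S(g)$ on the moduli space of genus $g\geq2$, and to estimate this maximum is the hyperbolic counterpart of the lattice packing problem. The related problem of minimizing the diameter is understood to first order: Budzinski, Curien and Petri \cite{BCP} showed that the minimum is asymptotic to $\log g$. As Balacheff, Despr\'e and Parlier point out in their comparison of the two invariants \cite{BDP}, there is no such result for the systole.

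The area of an embedded disk gives $S(g)\leq 2\log(4g-2)$. In the other direction, Buser and Sarnak \cite{BuserSarnak} used congruence covers of arithmetic surfaces to prove that
$$
\limsup_{g\to\infty}\frac{S(g)}{\log g}\geq\frac43 .
$$
Katz, Schaps and Vishne \cite{KSV} obtained the same constant over any totally real field, and Makisumi \cite{Makisumi} showed that it is sharp for these principal congruence covers. Schmutz Schaller \cite{SchmutzSchaller} conjectured that no surfaces do better, and whether $S(g)$ is asymptotic to $\frac43\log g$ is among the questions in \cite{Parlier}. Less is known if one asks for a surface in every large genus. Here Katz and Sabourau \cite{KatzSabourau} obtained the constant $\frac{19}{120}$, Liu and Petri \cite{LiuPetri} the constant $\frac29$, and Cai \cite{Cai} recently reached $1$.

We show that $\frac43$ can be exceeded, and in every large genus.

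\begin{thm}\label{thm:main}
For every sufficiently large $g$ there is a closed orientable hyperbolic surface $X$ of genus $g$ with
$$
\sys(X)\geq\left(\frac43+\frac1{1500}\right)\log g .
$$
For infinitely many $g$ there is a closed orientable arithmetic surface $X$ of genus $g$ with
$$
\sys(X)\geq\left(\frac43+\frac1{400}\right)\log g .
$$
\end{thm}

The two increments are small and have not been optimized. What matters is that they affect the leading term: Schmutz Schaller's conjecture fails even in the weak form $S(g)\leq(\frac43+o(1))\log g$. A proof of the conjecture is claimed in the recent preprint \cite{BM}. In Remark \ref{rem:BM} we point to a step of that argument which does not hold.

The surfaces of Buser and Sarnak also give the classical constant $\frac{4}{9\pi}$ in the lower bound for the optimal systolic ratio of Riemannian surfaces. Since a hyperbolic surface has area $4\pi(g-1)$, this constant is not optimal either.

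\begin{cor}
Let ${\rm SR}(g)$ be the supremum of $\sys^2/\area$ over all Riemannian metrics on the closed orientable surface of genus $g$. Then
$$
\liminf_{g\to\infty}\frac{g}{(\log g)^2}\,{\rm SR}(g)>\frac{4}{9\pi}.
$$
\end{cor}

The constant $\frac43$ comes from groups whose non-trivial elements have trace at least $T$ in absolute value, and whose coarea is about $T^{3/2}$. We obtain such a gap in the traces by confining them to a quadratic order $R$ over a totally real field $K$ of degree at least $2$. The size $T$ of the gap is about the norm of the relative discriminant of $R$, and the coarea is again about $T^{3/2}$. However, at each prime whose cube divides this discriminant, the matrix $-1$ can be adjoined to the local group while the traces stay in $R$. This halves the area and preserves the gap. With $\omega$ such primes the area is divided by $2^\omega$, and class field towers allow us to take $\omega$ proportional to $\log g$.

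The idea of turning a factor $2^\omega$ into a power by means of towers with many small primes is borrowed from OpenAI's disproof of the Erd\H{o}s unit distance conjecture (see \cite{Remarks,Sawin}). The towers themselves are due to Golod and Shafarevich, with a refinement by Hajir, Maire and Ramakrishna \cite{HMR}.

Section \ref{sec:prelim} collects the number theory that we need. In Section \ref{sec:main} we build the arithmetic surfaces and prove the second statement of Theorem \ref{thm:main}. In Section \ref{sec:final} we glue them together to prove the first, and we close with a few questions.

\section{Setup}\label{sec:prelim}

All surfaces are closed, connected and orientable. For a hyperbolic surface $X$ of genus $g$ we set $h(X)=g-1=\area(X)/4\pi$. For a number field $K$, we write $O_K$ for its ring of integers, $\Delta_K$ for its discriminant and $\N$ for the absolute norm. We will use the bound $\zeta_K(2)\leq(\pi^2/6)^{[K:\Q]}$.

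\step{Quaternion algebras}

Let $F\subset\R$ be a totally real field. Let $B$ be a quaternion division algebra over $F$ which is split at the given real place and ramified at the other real places, and let $\OO$ be a maximal order of $B$. The group $\OO^1$ of elements of reduced norm $1$ is a cocompact discrete subgroup of $\SL_2(\R)$. We use three standard facts, for which we refer to \cite{MR}.

\begin{itemize}
\item[(Q1)] By \cite[Theorem 11.1.1]{MR},
$$
\area(\OO^1\backslash\HH)=\frac{8\pi\,\zeta_F(2)\,\Delta_F^{3/2}}{(4\pi^2)^{[F:\Q]}}\prod_{\mathfrak P}(\N(\mathfrak P)-1),
$$
where the product is over the finite primes at which $B$ is ramified.

\item[(Q2)] If an ideal $\mathfrak a$ of $O_F$ is coprime to these primes, there is an isomorphism $\OO/\mathfrak a\OO\cong M_2(O_F/\mathfrak a)$ which takes reduced trace and norm to trace and determinant. By strong approximation, $\OO^1\to\SL_2(O_F/\mathfrak a)$ is onto.

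\item[(Q3)] If $\gamma\in\OO^1$ and $\gamma\neq1$, then $x=2-\tr\gamma=\nrd(\gamma-1)$ is non-zero, and $0<\tau(x)\leq4$ for every embedding $\tau:F\to\R$ other than the given one.
\end{itemize}

\step{Fields with many small primes}

The following is a variant of \cite[Lemma 11]{Sawin}. We repeat the short proof with our parameters.

\begin{prop}\label{prop:tower}
For every power of two $n\geq2$ there is a totally real field $K$ of degree $n$ such that $\log\Delta_K\leq10001\,n$, and such that at least $295000\,n$ prime ideals of $K$ have norm at most $4\cdot10^{14}$ and lie above rational primes $p>5$ with $p\equiv1 \bmod 4$.
\end{prop}

\begin{proof}
Let $D$ be the product of the $2262$ primes below $20000$. Then $\log D<20000$ by \cite[Theorem 18]{RS}, and $E=\Q(\sqrt D)$ has discriminant $4D$. For $y\geq800$ there are more than $y/(2\log y)$ primes $p\leq y$ with $p\equiv1\bmod4$ \cite[Corollary 1.6]{BMOR}. For $y=2\cdot10^7$ this number exceeds $594000$, so we can choose a set $P$ of $590000$ such primes between $20000$ and $2\cdot10^7$.

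Let $G$ be the Galois group of the maximal totally real unramified pro-$2$ extension of $E$. By genus theory its minimal number of generators $d$ is at least $2260$. By Shafarevich's bound \cite[Theorem 10.7.12]{NSW}, it has a presentation with $d$ generators and at most $d+2$ relations. For each prime of $E$ above some $p\in P$, add one relation: kill its Frobenius element if $p$ is inert in $E$, and the square of its Frobenius element if $p$ is split. All these elements lie in the Frattini subgroup of $G$, the former because an inert prime is principal. The quotient therefore still needs $d$ generators, and its number of relations is at most
$$
d+2+1180000\leq d^2/4 .
$$
By the Golod--Shafarevich theorem \cite[Section 3.9]{NSW}, a finite $2$-group with $d$ generators needs more than $d^2/4$ relations. So the quotient is infinite, and it has an open normal subgroup of index $n/2$.

Let $K$ be the fixed field of this subgroup. It is unramified over $E$, so $\Delta_K=(4D)^{n/2}$. Each $p\in P$ is unramified in $K$ with residue degrees at most $2$. It thus lies below at least $n/2$ primes of $K$, each of norm at most $p^2$.
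\end{proof}

\section{Arithmetic surfaces with large systole}\label{sec:main}

Let $K$ be a totally real field of degree $n\geq2$, with embeddings $\sigma_1,\dots,\sigma_n$. For $b\in K$ we write $b_j=\sigma_j(b)$. Let $\fn$ be a product of $\omega$ distinct prime ideals of $K$, all lying above rational primes $p>5$ with $p\equiv1\bmod4$. Finally, let $A$ be a real number such that
\begin{equation}\label{eq:A}
A\geq\sqrt n\,30^n\,\Delta_K\,\N(\fn)^3 .
\end{equation}
We attach a family of surfaces to these data, and only choose the data at the end of the section. Since $n$ will grow, we can afford to lose factors that are exponential in $n$, but no more.

\step{The order}

We start with an integer of $K$ that satisfies prescribed congruences and has one very large conjugate. The use of transference for ideal lattices follows Bayer-Fluckiger \cite{Bayer}.

\begin{lem}\label{lem:a}
There is an $a\in O_K$ such that $a^2+4$ lies in $\fn^3$ and is coprime to $30$, and
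$$
\frac A2\leq a_1\leq\frac{3A}2,\qquad\sum_{j\geq2}a_j^2\leq\frac n4 .
$$
\end{lem}

\begin{proof}
If $p\equiv1\bmod4$, then $-4$ is a square modulo $p^3$. By the Chinese remainder theorem there is an $a'\in O_K$ with $a'^2+4\in\fn^3$ and $a'\equiv15\bmod30$. Set $\mathfrak b=30\,\fn^3$. Every $a\in a'+\mathfrak b$ has the two arithmetic properties required.

Let $W=\N(\mathfrak b)\Delta_K$ and embed $K$ in $\R^n$ by $\iota(b)=(b_1/W,b_2,\dots,b_n)$. The dual of the lattice $\iota(\mathfrak b)$ consists of the vectors $(Wc_1,c_2,\dots,c_n)$ with $c\in(\mathfrak b\mathfrak D)^{-1}$, where $\mathfrak D$ is the different of $K$. For $c\neq0$ the product of these coordinates has absolute value at least $1$. By the inequality of arithmetic and geometric means, every non-zero dual vector has length at least $\sqrt n$.

Banaszczyk's theorem \cite[Theorem 2.2]{Banaszczyk} states that the covering radius of a lattice in $\R^n$, multiplied by the length of a shortest non-zero dual vector, is at most $n/2$. Hence some $a\in a'+\mathfrak b$ has $\iota(a)$ within distance $\sqrt n/2$ of $(A/W,0,\dots,0)$. As \eqref{eq:A} says that $A\geq\sqrt n\,W$, this $a$ satisfies the inequalities.
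\end{proof}

Fix such an $a$. Define $\lambda_j\geq1$ by $\lambda_j-\lambda_j^{-1}=|a_j|$, and set $\lambda=\lambda_1$. We have $\log\lambda_j\leq|a_j|/2$, and $\sum_{j\geq2}|a_j|\leq n/2$ by Cauchy--Schwarz. Therefore
\begin{equation}\label{eq:lambda}
\frac A2\leq\lambda\leq2A,\qquad\prod_{j\geq2}\lambda_j\leq e^{n/4},
\end{equation}
and, since $4\sqrt e<7$,
\begin{equation}\label{eq:norm}
\N(a^2+4)=\prod_{j=1}^n(\lambda_j+\lambda_j^{-1})^2\leq7^n\lambda^2 .
\end{equation}

Let $\alpha$ be a solution of
$$
\alpha^2-a\alpha-1=0 .
$$
The two roots of $y^2-a_jy-1$ are real, have opposite signs, and have absolute values $\lambda_j$ and $\lambda_j^{-1}$. If $\alpha$ were in $K$ it would be a unit, and we would get $\lambda\leq\prod_{j\geq2}\lambda_j$, contrary to \eqref{eq:A} and \eqref{eq:lambda}. So $F=K(\alpha)$ is a totally real quadratic extension of $K$. We denote its non-trivial automorphism over $K$ by $x\mapsto\bar x$, so that $\bar\alpha=-1/\alpha$. For each $j$, let $\tau_j$ be an extension of $\sigma_j$ to $F$ with $|\tau_j(\alpha)|=\lambda_j$. We view $F$ as a subfield of $\R$ through $\tau_1$.

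Our traces will lie in the order
$$
R=O_K[\alpha]=O_K\oplus O_K\,\alpha .
$$
Like every $O_K$-order in a quadratic extension, it has the form $R=O_K+\ff O_F$ for an ideal $\ff$ of $O_K$. If $\fd$ is the relative discriminant of $F/K$, then
\begin{equation}\label{eq:disc}
(a^2+4)=\ff^2\fd\qquad\text{and}\qquad\Delta_F=\Delta_K^2\,\N(\fd).
\end{equation}
In particular $\ff$ is coprime to $30$.

\step{The gap}

The next lemma is the source of the systole bound. The case $s=1$ suffices for this section, and the case $s=3$ will be used to reach every genus.

\begin{lem}\label{lem:gap}
Let $s\in\{1,3\}$ and let $m\geq4\lambda^{(s-1)/(2n)}$ be an integer. Suppose that $x\in m^2R$ satisfies $0<\tau(x)\leq4$ for every embedding $\tau\neq\tau_1$ of $F$. Then $|x|\geq4\lambda^{2s}$.
\end{lem}

\begin{proof}
Consider
$$
z=\frac{\alpha^s\bar x-\bar\alpha^sx}{\alpha-\bar\alpha}.
$$
This is the coefficient of $\alpha$ when $\alpha^s\bar x\in m^2R$ is written in the basis $1,\alpha$. Hence $z\in m^2O_K$. Because $s$ is odd and $\bar\alpha=-1/\alpha$, its conjugates are
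\begin{equation}\label{eq:z}
z_j=\frac{\lambda_j^s\,\tau_j(\bar x)+\lambda_j^{-s}\,\tau_j(x)}{\lambda_j+\lambda_j^{-1}} .
\end{equation}
For $j\geq2$, both $\tau_j(x)$ and $\tau_j(\bar x)$ lie in $(0,4]$, and so $0<z_j\leq4\lambda_j^{s-1}$. Since $n\geq2$, this shows that $z\neq0$. It follows that
$$
|z_1z_2\cdots z_n|\geq m^{2n}\geq16^n\lambda^{s-1}.
$$
By \eqref{eq:lambda} we have $z_2\cdots z_n\leq4^{n-1}e^{n/2}\leq7^n/4$, and therefore $|z_1|\geq8\lambda^{s-1}$.

On the other hand $\tau_1(\bar x)\in(0,4]$, so \eqref{eq:z} gives $|z_1|\leq4\lambda^{s-1}+\lambda^{-s-1}|x|$. The two estimates together prove the lemma.
\end{proof}

\step{The congruence subgroup}

An element of $O_F$ lies in $R$ exactly when its class in $O_F/\ff O_F$ lies in the subring $O_K/\ff$. So we want a large subgroup of $\SL_2(O_F/\ff O_F)$ with traces in this subring. The obvious one is $\SL_2(O_K/\ff)$, of index about $\N(\ff)^3$. At each prime dividing $\fn$ one can do twice as well.

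\begin{lem}\label{lem:local}
There is a subgroup $H$ of $\SL_2(O_F/\ff O_F)$, of index at most $2^{-\omega}\zeta_K(2)\,\N(\ff)^3$, all of whose elements have trace in $O_K/\ff$.
\end{lem}

\begin{proof}
At an odd prime the valuation of $\fd$ is at most $1$. As $\fn^3$ divides $\ff^2\fd$, every prime dividing $\fn$ divides $\ff$.

We take $H$ to be a product of groups $H_\fp$ over the primes $\fp$ dividing $\ff$. Let $\fp^\nu$ be the exact power of $\fp$ in $\ff$, let $q=\N(\fp)$, and set
$$
C=O_K/\fp^\nu,\qquad C'=O_F/\fp^\nu O_F .
$$
Note that $|\SL_2(C')|\leq|C'|^3=q^{6\nu}$. If $\fp\nmid\fn$ we take $H_\fp=\SL_2(C)$, whose index in $\SL_2(C')$ is at most $q^{3\nu}(1-q^{-2})^{-1}$.

Suppose now that $\fp\mid\fn$. Since $\fp$ is odd, the localization of $O_F$ at $\fp$ has a basis $1,\theta$ over that of $O_K$, where $\theta^2=\delta\in K$ has the same valuation as $\fd$. Thus $C'=C\oplus C\theta$, and $2\nu+v_\fp(\delta)\geq3$ by \eqref{eq:disc}. Consider the additive group
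$$
J=\fp C\oplus\fp^{\nu-1}C\theta ,
$$
which has $q^{\nu-1}\cdot q=q^\nu$ elements. We have $\fp^\nu C\theta=0$ and $\fp^{2\nu-2}\delta C\subset\fp C$, so that
\begin{equation}\label{eq:J}
J\cdot J\subset\fp C= J\cap C .
\end{equation}
In particular $J$ is closed under products and its elements are nilpotent, so $1+J$ is a multiplicative group. Likewise,
$$
U=\{1+Y\mid Y\in M_2(J),\ \det(1+Y)=1\}
$$
is a subgroup of $\SL_2(C')$. In an element of $U$ the entries $Y_{11},Y_{12},Y_{21}\in J$ are arbitrary, and they determine $1+Y_{22}=(1+Y_{12}Y_{21})/(1+Y_{11})\in1+J$. Hence $|U|=q^{3\nu}$. The determinant condition reads $\tr Y=-\det Y$, so by \eqref{eq:J} the traces of $U$ lie in $C$.

Since $2$ is a unit, $-1\notin U$. The group $H_\fp=\pm U$ thus has order $2q^{3\nu}$ and index at most $q^{3\nu}/2$, and its traces still lie in $C$. Multiplying the indices gives the lemma.
\end{proof}

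\step{The surfaces}

Let $B$ be the quaternion algebra over $F$ that is ramified exactly at the $2n-1$ real places other than $\tau_1$ and at one prime $\mathfrak P$ above $2$. Let $\OO$ be a maximal order of $B$, and identify $\OO/\ff\OO$ with $M_2(O_F/\ff O_F)$ as in (Q2). By a \emph{level} we mean an integer $m=3^i5^j$ with $i,j\geq1$. For a level $m$ we define
$$
\Gamma_m=\{\gamma\in\OO^1\mid\gamma\equiv1\bmod m\OO\ \text{ and }\ (\gamma\bmod\ff\OO)\in H\},\qquad X_m=\Gamma_m\backslash\HH .
$$

\begin{prop}\label{prop:surfaces}
For every level $m$, the quotient $X_m$ is a closed hyperbolic surface with $\sys(X_m)\geq4\log\lambda$. If $m\geq4\lambda^{1/n}$, then $\sys(X_m)\geq12\log\lambda$. Moreover
$$
h(X_m)=V\cdot(m/15)^{6n},\qquad\text{where}\qquad V=h(X_{15})\leq2^{-\omega}\,15^{6n}\,\Delta_K^3\,\lambda^3 .
$$
\end{prop}

\begin{proof}
Let $\gamma\in\Gamma_m$ be different from $1$, and let $x=2-\tr\gamma=\nrd(\gamma-1)$. As in \cite{BuserSarnak,KSV}, the first congruence gives $x\in m^2O_F$. The second gives $x\in R$. Since $O_F/R$ is annihilated by $\ff$, which is coprime to $m$, we get $x\in m^2R$.

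By (Q3), Lemma \ref{lem:gap} applies with $s=1$, and also with $s=3$ if $m\geq4\lambda^{1/n}$. It yields
$$
|\tr\gamma|\geq4\lambda^{2s}-2\geq2\lambda^{2s}>2 .
$$
So $\gamma$ is hyperbolic. Its translation length $\ell$ satisfies $2e^{\ell/2}\geq2\cosh(\ell/2)=|\tr\gamma|$, whence $\ell\geq4s\log\lambda$. This proves the first two statements, and shows that $-1\notin\Gamma_m$.

The area of $X_m$ is therefore $\frac12[\OO^1:\Gamma_m]\area(\OO^1\backslash\HH)$. By (Q2), the index $[\OO^1:\Gamma_m]$ is the product of the index of $H$ and of
$$
|\SL_2(O_F/mO_F)|=m^{6n}\prod_{\mathfrak Q\mid15}\left(1-\N(\mathfrak Q)^{-2}\right),
$$
where $\mathfrak Q$ runs over primes of $F$. Thus $h(X_m)$ is proportional to $m^{6n}$. Finally we combine (Q1), the bound $\N(\mathfrak P)\leq4^n$, Lemma \ref{lem:local} and \eqref{eq:disc}:
\begin{align*}
V&\leq\frac{4^n\,\zeta_F(2)\,\Delta_F^{3/2}}{(4\pi^2)^{2n}}\cdot15^{6n}\cdot2^{-\omega}\zeta_K(2)\,\N(\ff)^3\\
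&\leq\left(\frac{4}{24^2}\cdot\frac{\pi^2}6\right)^n2^{-\omega}\,15^{6n}\,\Delta_K^3\,\N(a^2+4)^{3/2}.
\end{align*}
We conclude by \eqref{eq:norm}, because $\frac{4}{24^2}\cdot\frac{\pi^2}6\cdot7^{3/2}<1$.
\end{proof}

\step{The choice of data}

From now on everything depends on one large real parameter $u$, and implied constants are absolute. Let $n$ be the power of two such that
\begin{equation}\label{eq:n}
1.5\cdot10^7\,n<u\leq3\cdot10^7\,n ,
\end{equation}
and let $K$ be the field of degree $n$ given by Proposition \ref{prop:tower}. Set $\omega=\lfloor u/102\rfloor$, which is less than $295000\,n$, and let $\fn$ be the product of $\omega$ of the primes in that proposition. Set $A=e^u$. Since $3\log(4\cdot10^{14})<101$, we have
$$
\log\left(\sqrt n\,30^n\Delta_K\,\N(\fn)^3\right)\leq10005\,n+101\,\omega\leq(0.0007+0.9902)\,u<u ,
$$
so \eqref{eq:A} holds. By \eqref{eq:lambda}, $\log\lambda=u+O(1)$. Since $(\log2)/102>0.006795$ and $6\log75<26$, we also have
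\begin{equation}\label{eq:gain}
\log\left(2^{-\omega}\,75^{6n}\,\Delta_K^3\right)\leq-0.006795\,u+30030\,n+1 .
\end{equation}

\step{The proof of the second statement of Theorem \ref{thm:main}}

Take $u=3\cdot10^7\,n$, with $n$ running through the powers of two. Then $30030\,n=0.001001\,u$. By Proposition \ref{prop:surfaces} and \eqref{eq:gain}, the arithmetic surface $X_{15}$ and its genus $g=V+1$ satisfy
$$
\sys(X_{15})\geq4u-O(1),\qquad\log g\leq2.99421\,u+O(1).
$$
The systoles tend to infinity, so the genera do too. As $4/2.99421>1.3359>\frac43+\frac1{400}$, the statement follows. \qed

\section{Surfaces of every large genus}\label{sec:final}

To reach every genus we glue copies of the surfaces $X_m$ along slits. Gluing along one slit whose length is half the systole is a construction of Akrout and Muetzel \cite{AM}. We use many slits at once and then uniformize. Katz and Sabourau \cite{KatzSabourau} also pass through singular negatively curved metrics to fill in missing genera.

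\begin{lem}\label{lem:slit}
Let $Y_1$ and $Y_2$ be hyperbolic surfaces with systole at least $L\geq2$, and let $h_i=h(Y_i)$. For every integer $k$ with
$$
1\leq k\leq1+\frac{\min(h_1,h_2)}{L^2e^{L/2}}
$$
there is a hyperbolic surface $Z$ with $h(Z)=h_1+h_2+k$ and $\sys(Z)\geq L$.
\end{lem}

\begin{proof}
We first find $k$ geodesic segments of length $L/2$ in $Y_i$, pairwise at distance at least $L/2$. We call them slits. They are automatically embedded, since geodesic loops have length at least $L$.

On each segment of length $L/2$ mark at most $L$ points, at fixed positions, so that every point of the segment is within $\frac12$ of a marked one. Suppose that at most $k-1$ slits have been chosen, and draw a new segment from a uniformly random unit tangent vector. The geodesic flow preserves the Liouville measure, so each new marked point is uniformly distributed in $Y_i$. If the new segment comes within $L/2$ of an old one, then some new marked point is within $L/2+1$ of an old one. A ball of radius $\rho$ has area at most $\pi e^\rho$, so this has probability at most
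$$
(k-1)L^2\,\frac{\pi e^{L/2+1}}{4\pi h_i}\leq\frac e4<1 .
$$
The slits can thus be chosen one after the other.

Cut $Y_1$ and $Y_2$ open along their slits. Each slit becomes a boundary circle of length $L$ with two opposite corners of angle $2\pi$. Glue the circles of $Y_1$ to those of $Y_2$ by orientation reversing isometries that match the corners, and call the resulting $k$ circles seams. We obtain a closed orientable surface $Z_0$ of Euler characteristic $-2(h_1+h_2+k)$. Its metric is hyperbolic except at $2k$ cone points of angle $4\pi$.

We claim that a shortest non-contractible closed curve $c$ of $Z_0$ has length at least $L$. This is clear if $c$ lies in a seam. It is also clear if $c$ avoids the seams, as $c$ is then a closed geodesic of $Y_1$ or $Y_2$. Otherwise, each excursion of $c$ away from the seams is a geodesic arc $\beta$ in some $Y_i$, with endpoints on the slits and interior disjoint from them. If its endpoints are on different slits, then $\ell(\beta)\geq L/2$. If they are on the same slit, let $\beta'$ be the (possibly trivial) part of the slit between them. Distinct geodesic arcs of $Y_i$ are not homotopic with fixed endpoints, so
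$$
\ell(\beta)+\ell(\beta')\geq L ,
$$
and again $\ell(\beta)\geq L/2$. This proves the claim if $c$ has at least two excursions. If it has exactly one, the rest of $c$ lies in a single seam and projects to a path in the slit that joins the endpoints of $\beta$. Then $\ell(c)\geq\ell(\beta)+\ell(\beta')\geq L$, and the claim holds in all cases.

Finally, let $Z$ be the smooth hyperbolic surface in the conformal class of $Z_0$. We compare the two metrics by the argument of Ahlfors \cite{Ahlfors}. Near a cone point, the metric of $Z_0$ is the pullback of a hyperbolic metric by $w\mapsto w^2$. So it equals $\phi^2$ times the metric of $Z$, where $\phi\geq0$ is continuous and vanishes exactly at the cone points. Away from these points $\phi$ is smooth, and the Laplacian of $\log\phi$ on $Z$ equals $\phi^2-1$ because both metrics have curvature $-1$. Looking at a maximum of $\phi$, we find $\phi\leq1$. Every curve is therefore at least as long on $Z$ as on $Z_0$.
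\end{proof}

We return to the data attached to the parameter $u$ in Section \ref{sec:main}.

\begin{prop}\label{prop:every}
If $u$ is large enough, then for every integer $h\geq5^{6n}V\lambda^6$ there is a hyperbolic surface of genus $h+1$ with systole at least $12\log\lambda$.
\end{prop}

\begin{proof}
Set $L=12\log\lambda$, and let $\GG$ be the set of values $h(X)$ over all hyperbolic surfaces $X$ with $\sys(X)\geq L$. We first find an element of $\GG$ near each large multiple of $V$, and then correct the error with Lemma \ref{lem:slit}.

Let $M=4\lambda^{1/n}$. By \eqref{eq:n}, $M$ is greater than $15$ and is bounded independently of $u$. Let $I\geq2$ be the least integer with $3^I\cdot5\geq M$, so that $I$ is bounded too. For $1\leq i\leq I$, let $m_i$ be the smallest level of the form $3^i5^j$ that is at least $M$. Then $M\leq m_i\leq5M$. The integers $d_i=(m_i/15)^{6n}$ satisfy
$$
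(4/15)^{6n}\lambda^6\leq d_i\leq(M/3)^{6n},
$$
and $Vd_i\in\GG$ by Proposition \ref{prop:surfaces}. The surface $X_{15}$ contains an embedded open disk of radius $2\log\lambda$, which gives $V\geq\lambda^2/8$. Since $\log\lambda\geq10^7n$, it follows that
\begin{equation}\label{eq:big}
Vd_i\geq\lambda^7\qquad(1\leq i\leq I).
\end{equation}

Put $b=3^{6n}$. Each $d_i$ is $b^{i-1}$ times a power of $5$, and $d_I=b^{I-1}$. Let $t\geq IM^{6n}$ be an integer. We can choose $c_1,\dots,c_{I-1}\in\{0,\dots,b-1\}$ successively so that $t-c_1d_1-\dots-c_id_i$ is divisible by $b^i$ for each $i<I$. Every term $c_id_i$ is at most $M^{6n}$, so the last remainder is a non-negative multiple $c_Id_I$ of $d_I$. Thus $Vt$ is a sum of $r=c_1+\dots+c_I$ elements of $\GG$ of the form $Vd_i$. Applying Lemma \ref{lem:slit} $r-1$ times with $k=1$, and using \eqref{eq:big}, we obtain
\begin{equation}\label{eq:near}
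Vt+r-1\in\GG,\qquad\text{with}\quad1\leq r\leq Vt\lambda^{-7}.
\end{equation}

Now let $h\geq5^{6n}V\lambda^6$, and take
$$
t=\left\lfloor\frac{(1-\lambda^{-7})h}{2V}\right\rfloor .
$$
For large $u$ we have $h/3\leq Vt\leq h/2$, and $t\geq5^{6n}\lambda^6/3\geq I\,4^{6n}\lambda^6=IM^{6n}$. Let $h'=Vt+r-1\geq h/3$ be the element of $\GG$ given by \eqref{eq:near}, and set
$$
k=h-2h'=(h-2Vt)-2r+2 .
$$
We have $h\lambda^{-7}\leq h-2Vt\leq h\lambda^{-7}+2V$ and $2\leq2r\leq h\lambda^{-7}$. Consequently
$$
2\leq k\leq h\lambda^{-7}+2V\leq3\left(\lambda^{-1}+2\cdot5^{-6n}\right)\frac{h'}{\lambda^6}.
$$
Here $\lambda^6=e^{L/2}$. The factor in parentheses is exponentially small in $n$, whereas $L=O(n)$. So for large $u$ we have $k\leq h'/(L^2e^{L/2})$. Lemma \ref{lem:slit}, applied to two copies of a surface that realizes $h'$, shows that $h=2h'+k\in\GG$.
\end{proof}

\step{The proof of the first statement of Theorem \ref{thm:main}}

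By \eqref{eq:n} we have $30030\,n\leq0.002002\,u$. Proposition \ref{prop:surfaces} and \eqref{eq:gain} then give
$$
\log\left(5^{6n}V\lambda^6\right)\leq\log\left(2^{-\omega}\,75^{6n}\,\Delta_K^3\,\lambda^9\right)\leq8.99521\,u+O(1).
$$
Given a large integer $g$, take $u=(\log g)/8.9953$. Then $g-1\geq5^{6n}V\lambda^6$, and Proposition \ref{prop:every} provides a surface of genus $g$ with systole at least $12u-O(1)$. As $12/8.9953>1.334=\frac43+\frac1{1500}$, the proof of Theorem \ref{thm:main} is complete. \qed

\begin{remark}\label{rem:BM}
Theorem 1.1 of \cite{BM} asserts that $\sys(X)\leq\frac43\log\area(X)$ in large genus, which contradicts Theorem \ref{thm:main}. Its proof relies on the bound $\frac14+Ck/\area(X)$ for the $k$-th Laplace eigenvalue, with an absolute constant $C$ and with $k$ small compared to the area \cite[Theorem 2.2 and Proposition 3.2]{BM}. That bound would give at least $\varepsilon\area(X)/C-1$ eigenvalues in $[0,\frac14+\varepsilon]$. But along any sequence of surfaces whose systoles tend to infinity, the spectral density converges to that of $\HH$ (see \cite[Theorem 1.2]{ABB}). The number of these eigenvalues, divided by the area, then tends to
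$$
\frac1{4\pi}\int_0^\varepsilon\tanh(\pi\sqrt y)\,dy\leq\frac{\varepsilon^{3/2}}6 ,
$$
which is less than $\varepsilon/C$ for small $\varepsilon$. So the eigenvalue bound does not hold in the range where it is used.
\end{remark}

\noindent{\it Further questions.} The limit points of $S(g)/\log g$ are now known to lie in $[1.334,2]$, and with $\frac43$ ruled out there is no evident candidate for the limit, if it exists. Our method gains a factor $2$ at each prime while paying a fixed power of its norm, so optimizing it should not be expected to come close to $2$. Is $\limsup S(g)/\log g$ strictly less than $2$?

The trace fields of our arithmetic surfaces have degree comparable to $\log g$. Can the constant $\frac43$ be exceeded with trace fields of bounded degree, or by covers of a single surface?

Lastly, we have not estimated the diameters of these surfaces, and the question in \cite{BDP} about the asymptotic maximum of $\sys(X)/\diam(X)$ remains open. Can the systoles of Theorem \ref{thm:main} be combined with a diameter asymptotic to $\log g$?

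\end{document}
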